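\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dv}{\operatorname{div}_v}

\begin{document}
\title[Body Moving in a Plasma]{Convergence to equilibrium of a body moving in a self-consistent plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{kinetic, free boundary, Vlasov--Poisson, wake, Landau damping}
\subjclass[2020]{35Q83, 35R35, 70F40, 82D10}

\begin{abstract}
A small rigid disk is pulled by a constant force through an infinite collisionless plasma in three dimensions. The ions are reflected or absorbed by the disk and move in the field that they themselves create, according to the Vlasov--Poisson system with Boltzmann electrons or with linear screening. We assume that the undisturbed plasma is Penrose stable, that the disk is faster than its ions, and that no ion is re-emitted very slowly. We construct a steady motion, consisting of a terminal velocity $V_\infty$ and a wake, and we prove that it is asymptotically stable. Given any $a<2$, the velocity of a sufficiently small disk satisfies $V(t)-V_\infty=O(t^{-a})$. The interaction between the ions is not assumed to be weak.
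\end{abstract}

\maketitle

\section{Introduction}

In the mathematical theory of a body driven through a collisionless gas, the particles do not feel one another. Between their collisions with the body they move freely or, in the work of Chen and Strauss \cite{CS3}, under a prescribed force that is small and decays in time. Those authors named as their ultimate goal the treatment of a plasma, where the force may be produced by the particles themselves. In this paper we treat such a plasma, in the electrostatic approximation, for a small supersonic body. Does the body still reach a terminal velocity, and what does the plasma look like when it has?

A self-consistent force changes the problem in three ways. The body disturbs the plasma forever, so the force does not decay in time, and the terminal velocity has to be found together with a steady wake. The wake escapes Debye screening: its potential is expected to decay only like $|x|^{-2}$ \cite{AGP}. Finally, the ions thrown forward by the body create a field that deflects those that have yet to arrive. Thus the drag depends on the whole history even if no ion hits the body twice.

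The approach to a terminal velocity in a free gas was first analyzed by Caprino, Marchioro and Pulvirenti \cite{CMP}. Other initial velocities, reflection laws and geometries are treated in \cite{CCM,ACMP,CS1,CS2,Koike}; see also \cite{BCM}. A piston bounding a Boltzmann gas in a slab was recently studied in \cite{CDL}. For a screened plasma with no body, the stability of homogeneous equilibria is proved in \cite{BMM,HNR,HNX}. The closest work to ours is that of H\"ofer and Winter \cite{HW}. They consider a fast point charge, interacting with a screened plasma through a smooth potential, and justify the law of its deceleration on a long but finite time interval. Other related results concern the screening of a charge at rest \cite{AW}, a point charge in a small cloud of finite mass \cite{PWY}, and the sheath at a fixed plane wall \cite{STZ}. To our knowledge, neither the existence of a steady three-dimensional wake behind a body in such a plasma nor the convergence of the body to a nonzero terminal velocity has been proved before.

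Here is the model. The body is the disk $D(t)=X(t)e_1+D$, where $D=\{x\in\R^3: x_1=0,\ |x_\perp|\le\ep\}$. It is uncharged and transparent to the field, and it has unit mass per unit area. It is subject to a constant force $E$ and to a drag $F(t)$, both per unit area, so that
\begin{equation}\label{body}
\frac{dX}{dt}=V,\qquad \frac{dV}{dt}=E-F(t),\qquad X(0)=0,\quad V(0)=V_0.
\end{equation}
The ion distribution $f(t,x,v)$ and the potential $\phi(t,x)$ satisfy
\begin{gather}
\partial_tf+v\cdot\nabla_xf-\nabla\phi\cdot\nabla_vf=0\quad\text{outside }D(t),\label{vlasov}\\
-\Delta\phi+g(\phi)=\int (f-\mu)\,dv\quad\text{in }\R^3.\label{poisson}
\end{gather}
The function $\mu(v)$ describes the undisturbed plasma. The choice $g(\phi)=e^\phi-1$ corresponds to Boltzmann electrons and $g(\phi)=\phi$ to linear screening. The unit of length is the Debye length. On the face of the disk with normal $\pm e_1$, the outgoing distribution $f_+$ is obtained from the incoming one $f_-$ by
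\begin{equation}\label{bc}
f_+(V\pm p,v_\perp)=\kappa f_-(V\mp p,v_\perp)+\int_0^\infty K(p,q)f_-(V\mp q,v_\perp)\,dq,\qquad p>0.
\end{equation}
This is the law of \cite{CS3} with a specular part added, and we allow absorption. The balance of momentum gives
\begin{equation}\label{drag}
\begin{gathered}
F(t)=\frac1{|D|}\int_{D(t)}\int\operatorname{sgn}(V-v_1)L(|V-v_1|)f_-\,dv\,dS,\\
L(q)=(1+\kappa)q^2+\int_0^\infty p^2K(p,q)\,dp.
\end{gathered}
\end{equation}

Informally, our main result is the following. If $E$ is large enough for the disk to outrun the ions and if $\ep$ is small, then there is a steady motion, and the body and the plasma both converge to it. The body does so at a rate as close to $t^{-2}$ as we wish. Its initial velocity need not be close to the terminal one. The precise statement is Theorem \ref{main}.

Our hypotheses on $\mu$ and $K$ exclude ions that travel along with the disk, since these could be trapped in the wake. For this reason the theorem covers neither an untruncated Maxwellian nor the Gaussian kernels of \cite{CS3}. We expect that $t^{-2}$ is the true rate for a reflecting disk, because at time $t$ the $|x|^{-2}$ wake has formed only up to distance of order $t$. We do not prove a lower bound.

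As in \cite{CMP,CS3}, we look for a fixed point in a class of trial motions, which here includes the potential. As in \cite{HNR,HW}, we invert the linearized Vlasov--Poisson operator by means of its Green function (Section \ref{sec:linear}) and estimate the remaining charge density $N$ along characteristics, a method that goes back to \cite{BD}. The wake decays so slowly that the argument closes only if we control two derivatives of $N$, each with nearly a full extra power of decay. There are two obstacles. First, $f$ jumps across the shadow of the rim, and the derivatives of the field are singular at the disk. We therefore take the two derivatives in different ways (Lemma \ref{cross}). One uses a Galilean vector field, as in \cite{Sm}, centered at the time when the ion passes the disk. The other keeps the point of passage exactly fixed. Second, the field near the disk acts as a lens, so the straightening of characteristics in \cite{HNR} cannot be carried out globally. In Lemma \ref{lens} we straighten them only outside a set that depends on time and on the impact parameter. The estimates of $N$ are assembled in Section \ref{sec:source}. In Section \ref{sec:proof} we find the fixed point and show that it forgets its past.

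\section{Assumptions and preliminaries}\label{sec:setup}

We assume that $\mu\in C_c^\infty(\R^3)$ is nonnegative, not identically zero, and supported in $\{|v|\le v_*\}$. With $\hat\mu(k)=\int e^{-ik\cdot v}\mu\,dv$, we impose the Penrose condition
\begin{equation}\label{penrose}
\inf_{\operatorname{Im}\omega\le0,\ k\ne0}\big|1+|k|^2+\Pi(\omega,k)\big|>0,\qquad
\Pi(\omega,k)=|k|^2\int_0^\infty se^{-i\omega s}\hat\mu(sk)\,ds.
\end{equation}
The function $g$ is smooth, with $g(0)=0$ and $g'(0)=1$.

We assume that $0\le\kappa\le1$, that $K\ge0$ is smooth on $(0,\infty)^2$, and that $\kappa q+\int pK(p,q)\,dp\le q$. We require that $K(p,q)=0$ for $p\le p_0$, where $p_0>0$, and also for large $p$, locally uniformly in $q$. Finally, we assume $L'>0$. The drag in the undisturbed plasma,
\[
F_{00}(V)=\int L(V-v_1)\mu(v)\,dv,\qquad V>v_*,
\]
then has a positive derivative and tends to infinity. We assume that $E=F_{00}(V_E)$ for some $V_E>v_*$, and that
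\begin{equation}\label{V0}
V_0>\max\big(V_E-p_0,\ \tfrac12(V_E+v_*)\big).
\end{equation}
In particular, every $V_0\ge V_E$ is allowed. The initial distribution is $f_0=\mu+h_0\ge0$, where $h_0$ is supported in $\{|x|\le R_0,\ |v|\le v_*\}$ for a fixed $R_0$, and $\|h_0\|_{C^2}\le\ep$.

\begin{theorem}\label{main}
Let $1<a<2$. There are positive constants $\ep_0$, $c_E$, $C$ such that the following holds for $0<\ep\le\ep_0$.

\emph{(i)} The problem \eqref{vlasov}--\eqref{drag} has a steady solution with constant velocity $V_\infty$ and drag $F=E$, of the form $f_\infty(x-V_\infty te_1,v)$, $\phi_\infty(x-V_\infty te_1)$. It satisfies
\[
|V_\infty-V_E|\le C\ep^{1/2},\qquad |\phi_\infty(x)|+\la x\ra|\nabla\phi_\infty(x)|\le C\ep^{1/2}\la x\ra^{-a},
\]
and $\int|f_\infty(x,v)-\mu(v)|\,dv\le C\ep^{1/2}|x|^{-a}$ for $|x|\ge1$.

\emph{(ii)} The problem \eqref{body}--\eqref{drag} with data $(V_0,f_0)$ has a global solution with $V\in C^1([0,\infty))$ and $f\in L^\infty$. It satisfies
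\begin{gather}
|V(t)-V_\infty|\le|V_0-V_\infty|e^{-c_Et}+\frac{C\ep^{1/2}}{(1+t)^a},\label{Vdecay}\\
|\nabla\phi(t,X(t)e_1+x)-\nabla\phi_\infty(x)|\le\frac{C\ep^{1/2}}{(1+t)^a\la x\ra},\label{Gdecay}
\end{gather}
and $f(t,X(t)e_1+x,v)\to f_\infty(x,v)$ in $L^1_{loc}(\R^6)$ as $t\to\infty$.

Each of the two solutions is the only one of the form \eqref{fdef} for which $(V,\phi)$ belongs to the class $\W_{\delta_0}$ defined below, where $\delta_0>0$ is independent of $\ep$.
\end{theorem}

\begin{example}
A Maxwellian of any density and temperature satisfies \eqref{penrose}; see \cite{BMM}. Changing $\mu$ changes $\Pi$ by at most a constant times the $W^{3,1}$ norm of the difference. Hence \eqref{penrose} also holds for a Maxwellian that is cut off smoothly at a large enough speed.
\end{example}

\begin{example}
If $K=0$, then $p_0$ is arbitrary. The case $\kappa=1$ is specular reflection, and the case $\kappa=0$ is an absorbing body. A diffusely reflecting wall is given by $K(p,q)=qK_0(p)$, with $0\le K_0\in C_c^\infty(0,\infty)$ and $\int pK_0\,dp=1-\kappa$.
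\end{example}

We fix exponents
\[
1<\gamma<\alpha<\beta<2,\qquad 1+\alpha-\gamma=a.
\]
Constants, including those implied by $\lesssim$ and $\approx$, may depend on these exponents and on $\mu,g,\kappa,K,E,V_0,R_0$. They never depend on $\ep$ or on the small parameters $\delta,\eta$ introduced below, unless this is indicated. From now on $x$ is measured from the center of the disk, while velocities are still measured in the laboratory. We put
\[
\ell=\ell(x)=\operatorname{dist}(x,D)\ge|x_1|,\qquad r=r(x)=1+|x|\approx1+\ell,\qquad \Phi_\lambda=\ell^{-1/2}r^{1/2-\lambda}.
\]

By \eqref{V0} we can choose $c>0$ so small that the numbers
\[
W_-=\min(V_0,V_E)-c,\qquad W_+=\max(V_0,V_E)+c,\qquad p_1=(V_E-V_0)_++c
\]
satisfy $p_0\ge p_1+2c$ and $W_--v_*\ge p_1+3c$. Let $c_E=\min F_{00}'$ and $C_*=1+\max|E-F_{00}|$, both taken over $[W_-,W_+]$. The class $\W_\delta$ of \emph{trial motions} consists of the pairs $(W,\phi)$, defined for all $t\in\R$, with the following properties. The velocity $W$ satisfies
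\begin{equation}\label{classW}
W_-\le W\le W_+,\qquad |W'|\le C_*,\qquad W(s)-W(\tau)\le p_1\quad\text{for }s\ge\tau.
\end{equation}
The potential is measurable in $t$ and $C^1$ in $x$, with $|\phi|\le\delta r^{-\alpha}$. The field $G=-\nabla\phi$ is $W^{2,\infty}_{loc}$ in $x$ away from $D$, and
\begin{equation}\label{classG}
|G|\le\delta r^{-1-\alpha},\qquad|\nabla G|\le\delta\ell^{-1/2}r^{-3/2-\alpha},\qquad|\nabla^2G|\le\delta\ell^{-3/2}r^{-1/2-\beta}.
\end{equation}
This class is convex. Until the last section we fix $(W,\phi)\in\W_\delta$ with $\delta$ small.

The \emph{ray} through $(t,x,v)$ is the characteristic without collisions, that is, the solution of $z'=u-We_1$, $u'=G(s,z)$ with $(z,u)(t)=(x,v)$. Thus
\begin{equation}\label{ray}
z(s)=z_0(s)+\int_s^t(s'-s)G(s',z(s'))\,ds',\qquad z_0(s)=x-(t-s)v+e_1\int_s^tW.
\end{equation}
We call $z_0$ the \emph{free ray}. A ray is \emph{primary} if its velocity lies in $B=\{|v|\le v_*+c\}$ at some time. As long as $|u|\le v_*+2c$ we have $z_1'\le-c$, so that $\int|G(s,z)|\,ds\lesssim\delta$. By continuity these bounds hold for all time. A ray is \emph{secondary} if it leaves the plane $\{x_1=0\}$ at a time $\tau$ with a velocity $w$ such that $w_1-W(\tau)\ge p_1+c$ and $|w|$ is less than a large fixed constant. We follow such a ray only for $s\ge\tau$. By \eqref{classW} and the same argument, it satisfies $z_1'\ge c/2$. So every primary or secondary ray meets the plane exactly once. We denote the time, point and velocity of this crossing by $(\tau,y,w)$. Since $|\nabla G|\lesssim\delta|x_1|^{-1/2}$ is integrable along these rays, Gronwall's inequality shows that they are uniquely determined and depend continuously on their data and on $(W,G)$.

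For $v\in B$ we define
\[
I=\int_{-\infty}^tG(s,z(s))\,ds,\qquad I_0=\int_{-\infty}^tG(s,z_0(s))\,ds,\qquad h=1_{t\ge0}\,h_0(z(0),u(0)).
\]
If the disk were permeable, the distribution would be $f^p=\mu(v-I)+h$, extended by zero for $v\notin B$. To account for the disk, let $S(\tau,y,w)=-f^p(\tau,y,w)$ for $w_1<W(\tau)$. For $w_1>W(\tau)$, let $S$ be the right side of \eqref{bc} with the upper sign, with $V=W(\tau)$ and $f_-=f^p$. This second part of $S$ is supported in $w_1-W(\tau)\ge p_1+2c$, so it is carried by secondary rays. We set
\begin{equation}\label{fdef}
f=f^p+f^s,\qquad f^s(t,x,v)=1_\Sigma(\tau,y)\,S(\tau,y,w),
\end{equation}
if the ray through $(t,x,v)$ is primary or secondary and $\tau<t$, and $f^s=0$ otherwise. In the \emph{initial value problem} we take $\Sigma=(0,\infty)\times D$ and use only trial motions with $W=V_0$ and $\phi=0$ for $t<0$. In the \emph{steady problem} we take $\Sigma=\R\times D$ and $h_0=0$, and use only trial motions that are independent of $t$.

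The function $f$ is nonnegative, is constant along characteristics outside $D$, and satisfies \eqref{bc}. This is the sense in which it solves \eqref{vlasov}. No ion hits the back of the disk, and none hits the front twice. The drag is therefore $F_{00}(W)+R$, where
\[
R(t)=\frac1{|D|}\int_D\int L(W(t)-v_1)(f^p-\mu)\,dv\,dy.
\]
Next we separate the linear response of the plasma from the rest of the charge. Put
\[
Q[G]=\int\big(\mu(v-I)-\mu(v)\big)dv,\qquad Q_0[G]=-\int\nabla\mu(v)\cdot I_0\,dv.
\]
Then \eqref{poisson} reads
\begin{equation}\label{lineq}
(1-\Delta)\phi-Q_0[-\nabla\phi]=N=N_1+N_2+N_3+N_4,
\end{equation}
where
\[
N_1=Q[G]-Q_0[G],\qquad N_2=\int f^sdv,\qquad N_3=\int h\,dv,\qquad N_4=\phi-g(\phi).
\]
In the next section we construct the inverse $\Gamma_W*$ of the operator on the left of \eqref{lineq}. The \emph{iteration scheme} sends $(W,\phi)$ to $(V_W,\phi_W)$, where
\begin{equation}\label{scheme}
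\phi_W=\Gamma_W*N,\qquad \frac{dV_W}{dt}=E-F_{00}(V_W)-R(t)\ \ (t>0),\qquad V_W=V_0\ \ (t\le0).
\end{equation}
In the steady problem, $V_W$ is instead the constant defined by $F_{00}(V_W)=E-R$.

\section{Effect of a charge on the plasma}\label{sec:linear}

In the laboratory frame, $Q_0[-\nabla\phi]=\int_0^\infty\!\int\nabla\phi(t-s,x-sv)\cdot\nabla\mu\,dv\,ds$ multiplies $e^{i(\omega t+k\cdot x)}$ by $-\Pi(\omega,k)$. So the left side of \eqref{lineq} has the symbol $1+|k|^2+\Pi$. Similar estimates of its inverse appear in \cite{HNR,HW}. We include a proof in the form that we need.

\begin{lemma}\label{kernel}
The multiplier $(1+|k|^2+\Pi)^{-1}$ has the kernel $\Gamma=\Gamma_0+\Gamma_1$, where $\Gamma_0$ is $e^{-|x|}/(4\pi|x|)$ times the Dirac mass at $t=0$, and $\Gamma_1$ is supported in $t\ge0$. With $\zeta=(t,x)$,
\[
|\nabla_x^j\Gamma_1(\zeta)|\lesssim|\zeta|^{-3}\la\zeta\ra^{-1-j},\qquad0\le j\le3.
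\]
\end{lemma}

\begin{proof}
Let $\xi=(\omega,k)$. The function $\Pi/|k|^2$ is homogeneous of degree $-2$ and smooth on $\R^4\setminus0$. Indeed, smoothness is clear for $k\ne0$, while for $|\omega|>v_*|k|$ the function equals $-\int(\omega+k\cdot v)^{-2}\mu\,dv$. In particular $\Pi$ is bounded, and \eqref{penrose} gives $|1+|k|^2+\Pi|\gtrsim\la k\ra^2$. The symbol of $\Gamma_1$ is
\[
\hat\Gamma_1=-\frac{\Pi}{(1+|k|^2)(1+|k|^2+\Pi)}.
\]
It follows that
\[
|\partial_\xi^j\hat\Gamma_1|\lesssim|\xi|^{-j}\quad(|\xi|\le2),\qquad
|\partial_\omega^i\partial_k^j\hat\Gamma_1|\lesssim|\xi|^{-2-i}\la k\ra^{-2-j}\quad(|\xi|\ge1).
\]
Decompose the first region smoothly into dyadic pieces $|\xi|\approx\Lambda\lesssim1$, and the second into pieces $\la k\ra\approx\Lambda\ge1$. By integration by parts, their contributions to $\nabla_x^j\Gamma_1$ are bounded by $C\Lambda^{4+j}(1+\Lambda|\zeta|)^{-10}$ and $C\Lambda^j(1+\Lambda|\zeta|)^{-10}$ respectively. Summing over $\Lambda$ gives the estimate. For fixed $k\neq0$, the symbol $\hat\Gamma_1$ is holomorphic and $O(\la\omega\ra^{-2})$ in $\operatorname{Im}\omega<0$. Hence $\Gamma_1=0$ for $t<0$.
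\end{proof}

In the frame of the disk the convolution becomes
\[
(\Gamma_W*N)(t,x)=\iint\Gamma(\zeta)N(s,x')\,ds\,dx',\qquad\zeta=\Big(t-s,\ x-x'+e_1\int_s^tW\Big),
\]
and $|\zeta|\approx(t-s)+|x-x'|$ uniformly in $W$.

\begin{lemma}\label{conv}
\emph{(a)} Let $1<\lambda<2$ and $|N|\le\Phi_\lambda$. Then $\psi=\Gamma_W*N$ is $C^1$ in $x$, solves $(1-\Delta)\psi-Q_0[-\nabla\psi]=N$, and satisfies $|\nabla\psi|\lesssim r^{-\lambda}$. For $\Lambda_0\geq1$, the integral of $|\nabla\Gamma||N|$ over $|\zeta|\ge\Lambda_0$ is $O(\Lambda_0^{-1-\lambda})$. Replacing $W$ by $\tilde W$ in $\Gamma_W$ changes $\nabla\psi$ by $O(r^{-\lambda}\sup|W-\tilde W|)$.

\emph{(b)} If $\ell^k|\nabla^kN|\le\Phi_\beta$ for $k=0,1,2$, then $(W,\Gamma_W*N)\in\W_C$.

\emph{(c)} If $(W,\phi)\in\W_\delta$ solves \eqref{lineq}, then $\phi=\Gamma_W*N$.
\end{lemma}

\begin{proof}
Write $\Phi(s)=s^{-1/2}(1+s)^{1/2-\lambda}$. The average of $\Phi_\lambda$ over a ball with center $x$ and radius $\Lambda$ is $O(\Phi(\ell(x)+\Lambda))$. This is clear if $\Lambda\le\ell(x)/2$, and otherwise follows from $\ell\ge|x_1|$ and $\lambda<3$. By Lemma \ref{kernel}, the dyadic shell $|\zeta|\approx\Lambda$ thus contributes to $\nabla^j\Gamma_W*N$ at most
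\begin{equation}\label{shell}
Cm_j(\Lambda)\Phi(\ell+\Lambda),\qquad m_j(\Lambda)=\Lambda^{\min(1,2-j)}\ \ (\Lambda\le1),\qquad m_j(\Lambda)=\Lambda^{-j}\ \ (\Lambda\ge1).
\end{equation}
Summing with $j=1$ gives the first two bounds in (a). The third follows in the same way, because $|\zeta||\nabla^2\Gamma_1|$ obeys the bound that we have for $\nabla\Gamma_1$. The equation in (a) and the identity in (c) hold by Plancherel's theorem for smooth compactly supported $N$ and $\phi$ respectively. They extend by truncation, mollification and dominated convergence. Here we use that $r^{-\lambda}$ is integrable along free primary rays and, for (c), that $|Q_0[G]|\lesssim\delta r^{-\alpha}$ by \eqref{bint} and \eqref{coarse} below.

For (b), take $\lambda=\beta$ and fix $(t,x)$. Split $N$ into a near part and a far part by means of the cutoff $1_{t-s\le\ell}\,\chi((x'-x)/\ell)$, where $\chi$ is smooth, equals $1$ near the origin and is supported in $\{|x|\le1/2\}$. On the far part we put all $j$ derivatives on the kernel. By \eqref{shell} it contributes $O(r^{-j-\beta})$ if $\ell\ge1$. If $\ell\le1$, it contributes $O(1)$ for $j\le1$ and $O(\ell^{3/2-j})$ for $j=2,3$. On the near part we put $i\le2$ derivatives on $N$ and the cutoff, and obtain the bound
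\[
C\ell^{-i}\Phi(\ell)\sum_{\Lambda\lesssim\ell}m_{j-i}(\Lambda).
\]
If $\ell\le1$, take $i=(j-1)_+$. This gives at most the same bounds as for the far part. If $\ell\ge1$, take $i=\min(j,2)$. This gives $r^{-j-\beta}\log(1+r)\lesssim r^{-j-\alpha}$ for $j\le2$, and $r^{-2-\beta}$ for $j=3$. These are the bounds required in $\W_C$.
\end{proof}

\section{Effect of the field on the particles}\label{sec:rays}

In this section and the next we may assume that $W$ and $G$ are smooth. Indeed, mollification in $(t,x)$ preserves \eqref{classW}, and it preserves \eqref{classG} up to a constant factor. The functions $N$ and $R$ converge pointwise away from $D$, so our estimates pass to the limit. That $G$ is a gradient will matter only in $N_4$.

Differentiating \eqref{ray} with respect to any parameter gives an equation of the form
\begin{equation}\label{jacobi}
J(s)=J_0(s)+\int_s^t(s'-s)\nabla G(s',z(s'))J(s')\,ds'.
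\end{equation}
We call a weight $\varpi(s)\ge0$ \emph{stable} if $\int_s^t(s'-s)|\nabla G|\varpi(s')\,ds'\lesssim\delta\varpi(s)$. In that case $|J_0|\le\varpi$ implies $|J|\le2\varpi$, by iteration.

We shall look at a ray in two ways. The first resolves the singularity of $G$ at the disk. Suppose that $\tau\le t$ and that $\ell(z(s))\gtrsim|\sigma|$ for $s\le t$, where $\sigma=s-\tau$. Put $T=t-\tau$ and $T_1=\min(T,1)$. Along the ray,
\[
|\nabla G|\lesssim\delta\omega_1=\delta|\sigma|^{-1/2}\la\sigma\ra^{-3/2-\alpha},\qquad
|\nabla^2G|\lesssim\delta\omega_2=\delta|\sigma|^{-3/2}\la\sigma\ra^{-1/2-\beta}.
\]
Since $1<\alpha,\beta<2$, we have
\begin{equation}\label{omega}
\int_\R\big(\la\sigma\ra^2\omega_1+|\sigma|\la\sigma\ra\omega_2\big)d\sigma<\infty,\qquad
\int_0^T\sigma^2(\sigma+T_1)\omega_2\,d\sigma\lesssim T_1\la T\ra^{2-\beta}.
\end{equation}
Using $s'-s\le|\sigma|+(s'-\tau)_+$, we see that $|\sigma|+T_1$ and $|\sigma|+1$ are stable weights.

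There is a constant $c_0>0$ such that every primary ray satisfies
\begin{equation}\label{away}
\begin{aligned}
\ell(z(s))&\gtrsim\ell(x)+t-s&&\text{if }x_1\ge-c_0\ell(x),\\
r(z(s))&\approx r(x)+t-s&&\text{if }x_1\ge-c_0r(x).
\end{aligned}
\end{equation}
To see the first statement, use $|z(s)-x|\lesssim t-s$ while $t-s$ is a small multiple of $\ell(x)$, and $z_1(s)\ge x_1+c(t-s)$ afterwards. The second is proved in the same way.

\begin{lemma}\label{front}
Let $x_1\ge-c_0\ell$. The first derivatives of $I$ in $(x,v)$, and its second derivatives that involve at least one $\partial_v$, are $O(\delta)$. Moreover, $|\partial_x^2I|\lesssim\delta(1+\ell^{-1/2})$. The same holds for $I_0$. For $t>0$ it also holds for $h$, with $\ep$ in place of $\delta$, and $h=0$ unless $t+r\lesssim1$. Consequently $\partial_w^jS$ $(j\le2)$ and $\partial_w^j\partial_{\tau,y}S$ $(j\le1)$ are bounded, where $\tau>0$ if $h_0\ne0$.
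\end{lemma}

\begin{proof}
By \eqref{away} we may take $\tau=t$ in the preceding discussion. Then $|\partial_xz|\lesssim1+|\sigma|$ and $|\partial_vz|\lesssim|\sigma|$. A second derivative $\D\D'z$ solves \eqref{jacobi} with
\[
|J_0|\le|\sigma|\int|\nabla^2G||\D z||\D'z|\,ds'.
\]
By \eqref{omega} the integral is $O(\delta)$ if one of the derivatives is $\partial_v$. By \eqref{away} it is $O(\delta(1+\ell^{-1/2}))$ in any case. Now differentiate the integrals defining $I$, $I_0$ and $u(0)$. The statement on the support of $h$ follows from \eqref{away}. For $S$ we apply these bounds at $x_1=0$, together with $|W'|\le C_*$ and the identity $\partial_tf^p=-(v-We_1)\cdot\nabla_xf^p-G\cdot\nabla_vf^p$.
\end{proof}

Next let $x_1\ne0$, and consider the rays through $(t,x)$ that have already crossed the plane. They are primary if $x_1<0$ and secondary if $x_1>0$. From now on $\tau$ is the crossing time, so that $T\approx|x_1|$. We show below that $(x,\tau,y)$ can be used as coordinates in place of $(x,v)$. Define the vector fields
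\[
Y_k=\partial_{x_k}\ \text{ at fixed }(\tau,y),\qquad Y'_j=\partial_{x_j}+T^{-1}\partial_{v_j}.
\]
For a function $A(x,v)$ put
\[
[A]=|A|+T|YA|+T|Y'A|+T^2\la T\ra^{\beta-2}|YY'A|.
\]
Then $[A\tilde A]\lesssim[A][\tilde A]$, and bounds on $[A]$ are preserved by composition with smooth functions.

\begin{lemma}\label{cross}
\emph{(a)} The map $v\mapsto(\tau,y)$ is injective, and $dv\approx T^{-3}d\tau\,dy$.

\emph{(b)} We have $[v]+[S(\tau,y,w)]\lesssim1$. On primary rays, $[I]\lesssim\delta$ and $[h]\lesssim\ep$. If the rays are replaced by free rays, then $[I_0]\lesssim\delta$.

\emph{(c)} Let $A$ be supported on a compact set of these rays, with $[A]\le1$, and let $\chi(\tau,y)$ be smooth. Then
\[
\Big|\nabla_x^2\int\chi(\tau,y)A\,dv\Big|\lesssim|x_1|^{-2}\la x_1\ra^{2-\beta}\int_{\operatorname{supp}A}\big(|\chi|+T_1|\partial_{\tau,y}\chi|\big)dv.
\]
\end{lemma}

\begin{proof}
Put $\nu=w_1-W(\tau)$, so that $|\nu|\approx1$. Differentiating $z_1(\tau)=0$, we find that any derivative $\D$ of the crossing data is given by
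\begin{equation}\label{crossing}
\D\tau=-\frac{(\D z_1)(\tau)}\nu,\qquad\D y_\perp=(\D z_\perp)(\tau)+w_\perp\D\tau,\qquad\D w=(\D u)(\tau)+G(\tau,y)\D\tau.
\end{equation}
Let $P=\partial_vz$. Since $\int|\sigma|\omega_1\,d\sigma<\infty$, equation \eqref{jacobi} gives $P(s)=-(t-s)(\mathrm{Id}+O(\delta))$ on $[\tau,t]$. By \eqref{crossing}, the Jacobian of $v\mapsto(\tau,y)$ has absolute value $|\det P(\tau)/\nu|\approx T^3$.

For the same reason, any solution of $|J''|\lesssim\delta\omega_1|J|$ with $J(\tau)=0$ satisfies
\begin{equation}\label{forward}
J(s)=\sigma\big(J'(\tau)+O(\delta|J'(\tau)|)\big),\qquad|J'(s)|\lesssim|J'(\tau)|.
\end{equation}
This applies to the difference of two rays with the same $(\tau,y)$, because $|x_1|\gtrsim|\sigma|$ on the segment joining them. If both pass through $x$ at time $t$, they must therefore coincide. This proves (a).

Applying \eqref{forward} to $J=Y_kz$, which equals $e_k$ at $s=t$, we get
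\[
|Yz|\lesssim|\sigma|/T,\qquad|Yu|\lesssim1/T.
\]
The field $Y'_jz$ solves \eqref{jacobi} with $J_0=(\sigma/T)e_j$. Therefore
\[
|Y'z|\lesssim(|\sigma|+T_1)/T,\qquad|Y'u|\lesssim1/T.
\]
Since $YT=0$, the field $YY'z$ solves \eqref{jacobi} with $J_0=\int_s^t(s'-s)\nabla^2G[Yz,Y'z]\,ds'$. By \eqref{omega}, $|J_0|\lesssim\delta T^{-2}(|\sigma|+T_1\la T\ra^{2-\beta})$. Hence
\[
|YY'z|\lesssim\delta T^{-2}\la T\ra^{2-\beta}(|\sigma|+T_1),\qquad|YY'u|\lesssim\delta T^{-2}\la T\ra^{2-\beta}.
\]
In the same way $YP$ solves \eqref{jacobi} on $[\tau,t]$ with $|J_0|\lesssim\delta\int_0^T\sigma^2\omega_2\,d\sigma\lesssim\delta T_1$, so that $|YP(\tau)|\lesssim\delta T_1$.

Now $Y$ annihilates $\tau$, $y$, $W(\tau)$ and $G(\tau,y)$. Thus \eqref{crossing} yields
\begin{equation}\label{Ydata}
[w]\lesssim1,\qquad|Y'(\tau,y)|\lesssim T_1/T,\qquad|YY'(\tau,y)|\lesssim T_1T^{-2}\la T\ra^{2-\beta}.
\end{equation}
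Together with Lemma \ref{front}, this gives $[S]\lesssim1$. Note that no second derivative of $S$ in $(\tau,y)$ occurs. The bounds on $v=u(t)$, $I$ and $I_0$ follow from those on $z$ and $u$ and from \eqref{omega}. So does the bound on $h$, because $|\tau|\lesssim1$ on its support. This proves (b).

For (c), integration by parts in $v$ gives
\[
\partial_{x_k}\partial_{x_j}\int\chi A\,dv=\int(Y_k+\dv Y_k)(Y'_j+\dv Y'_j)(\chi A)\,dv,
\]
where
\[
\dv Y_k=-Y_k\log|\det P(\tau)/\nu|,\qquad\dv Y_j'=-\frac{P_{1j}(\tau)}{\nu T^2}.
\]
By the bounds above, both divergences are $O(1/T)$, and $Y\dv Y'=O(T^{-2})$. Since $Y$ annihilates $\chi$ and $\partial_{\tau,y}\chi$, part (c) follows from \eqref{Ydata}.
\end{proof}

We shall use two kinds of cutoff in this lemma. One is $\chi=\chi_1(y/\eta)$, where $\chi_1\in C_c^\infty$ and $0<\eta\le1$. The other is a smooth approximation of $1_\Sigma$ from the inside, for which we put $\eta=\ep$. For fixed $(t,x)$, the points $(\tau,y)$ lie in a set of diameter $O(T)$. Inside that set, the disk of radius $\eta$ has area $O(\min(\eta,T)^2)$ and perimeter $O(\min(\eta,T))$. So in both cases part (a) gives, with $T\approx|x_1|$,
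\begin{equation}\label{cutoff}
\int\big(|\chi|+T_1|\partial_{\tau,y}\chi|\big)dv\lesssim T^{-2}T_1\min(\eta,T)\lesssim\eta^{1/2}T^{-1/2}\la T\ra^{-3/2}.
\end{equation}
When $T\approx\ell$, the right side is comparable to $\eta^{1/2}\Phi_2$.

Our second way of looking at a ray keeps track of its distance from the disk. It applies to primary rays. We distinguish two cases, with $r=r(x)$.
\begin{itemize}
\item[] \emph{Case I:} $x_1<-c_0r$. Let $(\tau_0,y_0)$ be the crossing of the free ray, so that $T_0=t-\tau_0\approx r$. Put $b=1+|y_0|$.
\item[] \emph{Case II:} $x_1\ge-c_0r$. Put $\tau_0=t$ and $b=r$.
\end{itemize}
In both cases let $\rho(s)=b+|s-\tau_0|$. Then $r(z_0(s))\approx\rho(s)$ for $s\le t$, and $b+|\partial_vb|+|\partial_v\tau_0|\lesssim r$. By Lemma \ref{cross}(a), applied to free rays in Case I,
\begin{equation}\label{bint}
\int_Bb^{-\lambda}dv\lesssim r^{-\min(\lambda,2)},\qquad\lambda>0,\ \lambda\ne2.
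\end{equation}
Let $\Xi=z-z_0$. Since $s'-s\le\rho(s)+\rho(s')$, a continuity argument in \eqref{ray} gives
\begin{equation}\label{coarse}
|\Xi|\lesssim\delta\rho b^{-\alpha},\qquad\int_{-\infty}^t|G|\,ds\lesssim\delta b^{-\alpha},\qquad\int_{-\infty}^t\rho^j|\nabla G|\,ds\lesssim\delta b^{j-1-\alpha}\quad(j=0,1,2).
\end{equation}
The integrals may be taken along any of the curves $z_0+\theta\Xi$, $0\le\theta\le1$. On all of them $r\approx\rho$. The singular factor $\ell^{-1/2}$ matters only where $\rho\approx1$, and it is integrable there because the curves cross the plane transversally. It follows that
\begin{equation}\label{rhostable}
\int_s^t(s'-s)|\nabla G|\rho(s')\,ds'\lesssim\delta\rho(s)b^{-\alpha},
\end{equation}
so $\rho$ is a stable weight. For $1<\lambda<2$, the inequality $s'-s\le|s-\tau_0|+(s'-\tau_0)_+$ gives
\begin{equation}\label{forcing}
\int_s^t(s'-s)\rho(s')^{-\lambda}ds'\lesssim r^{2-\lambda}\rho(s)/b.
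\end{equation}
Most of our errors will be bounded by the quantity
\begin{equation}\label{error}
\mathcal E_\lambda=r^{2-\lambda}b^{-1-\alpha},\qquad\text{for which}\qquad b^{-2\alpha}+b^{1-\alpha-\lambda}\lesssim\mathcal E_\lambda,\qquad\int_B\mathcal E_\lambda\,dv\lesssim r^{-\lambda}.
\end{equation}

The next lemma compares an average over true rays with the same average over free rays. It requires no regularity of the function being averaged.

\begin{lemma}\label{lens}
Let $1<\lambda<2$ and $j\ge0$. Suppose that $|H(s,x')|\le r(x')^{-\lambda-j}$, and that $A(s,v)$ is supported in $|v|\le v_*$ and satisfies $|A|+(b/r)|\partial_vA|\lesssim\rho^j$. Then
\[
\Big|\int_{-\infty}^t\int\big(H(s,z(s))-H(s,z_0(s))\big)A(s,v)\,dv\,ds\Big|\lesssim\delta r^{-\lambda}.
\]
\end{lemma}

\begin{proof}
Fix $s<t$ and put $\xi=-\Xi(s)/(t-s)$, so that $z(s;v)=z_0(s;v+\xi)$. We claim that
\begin{equation}\label{xi}
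|\partial_v\xi|+\frac rb|\xi|\lesssim\delta m,\qquad m=\frac{r\rho}{r+\rho}\,b^{-1-\alpha}.
\end{equation}
Let $c_1>0$ be small. If $t-s\le c_1r$, then $\rho\approx r$ on $[s,t]$. So \eqref{ray} and \eqref{coarse} give $|\xi|+|\partial_v\xi|\lesssim\delta b^{-\alpha}$, which implies \eqref{xi}. If $t-s\ge c_1r$, then $t-s\gtrsim r+\rho$, and the bound on $\xi$ follows from \eqref{coarse}. Moreover, at every time $s$ the field $\partial_v\Xi$ solves \eqref{jacobi} with
\[
|J_0|\le\int_s^t(s'-s)(t-s')|\nabla G|\,ds'\lesssim\int_s^t\big(\rho(s)+\rho(s')\big)\big(r+\rho(s')\big)|\nabla G|\,ds'\lesssim\delta r\rho(s)b^{-1-\alpha}.
\]
Since $\rho$ is stable, \eqref{xi} follows.

Where $\delta m$ is large, the map $v\mapsto v+\xi$ may fold, so we modify it. Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For a small constant $c_2$, put
\[
v'=v+\chi(\delta m/c_2)\,\xi.
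\]
Because $|\partial_v\log m|\lesssim r/b$, we have
\[
|\partial_vv'-\mathrm{Id}|+\frac rb|v'-v|\lesssim\min(c_2,\delta m).
\]
Thus $v\mapsto v'$ is a bi-Lipschitz map of $B$ onto a set containing the support of $A$. The quantities $b$ and $\rho$ change by at most a constant factor between $v$ and $v'$.

We have $z(s;v)=z_0(s;v')$ unless $\delta m\ge c_2$, and $H$ is $O(\rho^{-\lambda-j})$ at both points in any case. Hence
\[
\int H(s,z(s;v))A(s,v)\,dv=\int H(s,z_0(s;v'))A(s,v)\,dv+O\Big(\int_B\delta m\rho^{-\lambda}dv\Big).
\]
On the other hand, a change of variables gives
\[
\int H(s,z_0(s;v))A(s,v)\,dv=\int H(s,z_0(s;v'))A(s,v')\det(\partial_vv')\,dv,
\]
and $|A(s,v')\det(\partial_vv')-A(s,v)|\lesssim\delta m\rho^j$. So the expression in the lemma is bounded by
\[
C\delta\int_Bb^{-1-\alpha}\int_{-\infty}^t\rho^{-\lambda}\min(\rho,r)\,ds\,dv\lesssim\delta\int_B\mathcal E_\lambda\,dv\lesssim\delta r^{-\lambda}.\qedhere
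\]
\end{proof}

\section{Effect of the particles on the field}\label{sec:source}

We now estimate $N$. We write $N_1=\int n\,dv$, where
\begin{equation}\label{ndef}
n=M(v,I)-\nabla\mu(v)\cdot(I-I_0),\qquad M(v,I)=\mu(v-I)-\mu(v)+\nabla\mu(v)\cdot I.
\end{equation}
The function $M$ is smooth and vanishes to second order at $I=0$. By \eqref{coarse},
\begin{equation}\label{Ibound}
|I|+|I_0|\lesssim\delta b^{-\alpha},\qquad|I-I_0|\lesssim\delta^2b^{-2\alpha}.
\end{equation}
We begin with fields that have no singularity at the disk.

\begin{lemma}\label{smooth}
Suppose that, in addition to \eqref{classG}, we have $|\nabla G|\le\delta r^{-2-\alpha}$ and $|\nabla^2G|\le\delta r^{-2-\beta}$. Then $|\nabla^2N_1|\lesssim\delta^2r^{-2-\beta}$.
\end{lemma}

\begin{proof}
Let $Z_j=\partial_{x_j}+T_0^{-1}\partial_{v_j}$ in Case I and $Z_j=\partial_{x_j}$ in Case II. In Case I,
\[
Z_jz_0=\frac{s-\tau_0}{T_0}e_j,\qquad Z\tau_0=0,\qquad\dv Z_j=\frac{e_1\cdot e_j}{T_0(v_1-W(\tau_0))}.
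\]
So in both cases we have $r|Zz_0|\lesssim\rho$, $Z^2z_0=0$, $Z^2v=0$, and $r|Zv|+r|\dv Z|+r^2|Z\dv Z|\lesssim1$. It follows that
\begin{equation}\label{D2N}
r^2\nabla^2N_1=\int r^2Z^2n\,dv+O\Big(\int(|n|+r|Zn|)\,dv\Big).
\end{equation}
From \eqref{jacobi}, \eqref{rhostable} and \eqref{forcing} we obtain successively
\[
r|Zz|\lesssim\rho,\qquad r|Z\Xi|\lesssim\delta\rho b^{-\alpha},\qquad r^2|Z^2z|\lesssim\delta r^{2-\beta}\rho/b.
\]
Hence $r|ZI|\lesssim\delta b^{-\alpha}$ and $r^2|Z^2I|\lesssim\delta(b^{1-\beta}+\mathcal E_\beta)$. By \eqref{Ibound} and \eqref{error},
\[
|M|+r|ZM|+r^2|Z^2M|\lesssim\delta^2\mathcal E_\beta.
\]
Next, $|\nabla G(s,z)-\nabla G(s,z_0)|\lesssim\delta^2\rho^{-1-\beta}b^{-\alpha}$. Therefore
\[
r|Z(I-I_0)|\le r\int\big(|\nabla G(s,z)-\nabla G(s,z_0)||Zz_0|+|\nabla G(s,z)||Z\Xi|\big)ds\lesssim\delta^2\mathcal E_\beta.
\]
Finally,
\begin{align*}
Z^2(I-I_0)={}&\int\big(\nabla^2G(s,z)-\nabla^2G(s,z_0)\big)[Zz_0,Zz_0]\,ds\\
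&+\int\Big(\nabla^2G(s,z)[Zz,Zz]-\nabla^2G(s,z)[Zz_0,Zz_0]+\nabla G(s,z)Z^2z\Big)ds.
\end{align*}
Multiplied by $r^2$, the second line is $O(\delta^2b^{1-\alpha-\beta}+\delta^2\mathcal E_\beta)=O(\delta^2\mathcal E_\beta)$. By \eqref{error}, all the terms estimated so far contribute $O(\delta^2r^{-\beta})$ to \eqref{D2N}.

There remains the first line, multiplied by $r^2\nabla\mu(v)$ and integrated in $v$. To it we apply Lemma \ref{lens} with $\lambda=\beta$, $j=2$ and $H=\nabla^2G/\delta$. The amplitude is $A=r^2T_0^{-2}(s-\tau_0)^2\nabla\mu$ in Case I and $A=r^2\nabla\mu$ in Case II. This term is also $O(\delta^2r^{-\beta})$.
\end{proof}

\begin{theorem}\label{apriori}
For each $\eta\in(0,1]$ there is a constant $C_\eta$ such that, if $\ep\le\eta$ and $\delta\le1/C_\eta$, then
\[
\ell^k|\nabla^kN|\le\big(C\ep^{1/2}+C\eta^{1/2}\delta+C_\eta\delta^2\big)\Phi_\beta,\qquad k=0,1,2.
\]
Moreover, $|R|\lesssim\delta+\ep$.
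\end{theorem}

\begin{proof}
The bound on $R$ follows from $|f^p-\mu|\lesssim\delta+\ep$. By interpolation on balls of radius $\ell/2$, it suffices to treat $k=0$ and $k=2$.

The bounds defining $\W_\delta$ give $|N_4|+\ell^2|\nabla^2N_4|\lesssim\delta^2\Phi_\beta$. The term $N_2$ vanishes unless a ray from $D$ reaches $x$, in which case $T\approx|x_1|\approx\ell$. So Lemma \ref{cross} and \eqref{cutoff} give
\begin{equation}\label{N2}
\int|f^s|\,dv\lesssim\ep^{1/2}\Phi_2,\qquad\ell^2|\nabla^2N_2|\lesssim\ep^{1/2}\Phi_\beta.
\end{equation}
On the support of $h$ we have $b\le\rho(0)\lesssim1$. By \eqref{bint}, this support has measure $O(r^{-2})$ in $v$. Hence $|N_3|\lesssim\ep r^{-2}$. We also have $\ell^2|\nabla^2N_3|\lesssim\ep r^{-\beta}$. This follows from Lemma \ref{front} if $x_1\ge-c_0\ell$, and from Lemma \ref{cross} with $\chi=1$ otherwise. Furthermore, $|N_1|\lesssim\delta^2r^{-2}$ by \eqref{ndef}, \eqref{Ibound} and \eqref{bint}.

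It remains to estimate $\nabla^2N_1$. Let $C_1$ be a large constant. Suppose first that $\ell\le C_1\eta$. We estimate $Q$ and $Q_0$ separately, by Lemma \ref{front} if $x_1\ge-c_0\ell$ and by Lemma \ref{cross} with $\chi=1$ otherwise. This gives $\ell^2|\nabla^2N_1|\lesssim\delta\lesssim\eta^{1/2}\delta\Phi_\beta$.

Now suppose that $\ell>C_1\eta$. Let $\chi_0$ be smooth, equal to $1$ for $|x|\le2$ and to $0$ for $|x|\ge3$. Let $G_\eta$ be the mollification of $G$ in $x$ at scale $\eta$. Put
\[
G^\flat=G+\chi_0(x/\eta)(G_\eta-G),\qquad G^\sharp=G-G^\flat.
\]
Since $|\nabla G|\lesssim\delta|x_1|^{-1/2}$, on the ball $|x|\le3\eta$ we have $|G_\eta-G|\lesssim\delta\eta^{1/2}$ and $|\nabla^jG_\eta|\lesssim\delta\eta^{1/2-j}$ for $j=1,2$. Also $\ell\lesssim\eta$ on this ball, and $\ell\ge\eta$ where the cutoff is not constant. Hence $G^\flat$ and $G^\sharp$ satisfy \eqref{classG} with $C\delta$ in place of $\delta$, uniformly in $\eta$. Moreover, $G^\flat$ satisfies the hypothesis of Lemma \ref{smooth} with $C_\eta\delta$ in place of $\delta$. We write
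\begin{equation}\label{split}
N_1=\big(Q[G^\flat]-Q_0[G^\flat]\big)+\big(Q[G]-Q[G^\flat]\big)-Q_0[G^\sharp].
\end{equation}
By Lemma \ref{smooth}, the second derivatives of the first term are $O(C_\eta\delta^2r^{-2-\beta})$.

The backward rays of $G$ and $G^\flat$ coincide until they enter the ball $|x|\le3\eta$. So the other two terms in \eqref{split} involve only rays, true or free, that meet this ball. Such rays cross the plane at $|y|\lesssim\eta$. If $C_1$ is large, they exist only when $x_1<0$ and $|x_1|\approx\ell$. Choose $\chi_1\in C_c^\infty$ so that $\chi_1(y/\eta)=1$ on all these rays. Then
\[
Q[G]-Q[G^\flat]=Q_\eta[G]-Q_\eta[G^\flat],\qquad Q_\eta[G]=\int\chi_1(y/\eta)\big(\mu(v-I)-\mu(v)\big)dv,
\]
and the factor $\chi_1(y_0/\eta)$, with $y_0$ the crossing point of the free ray, may be inserted in $Q_0[G^\sharp]$. By Lemma \ref{cross}(b), each of the three integrands is a cutoff times a function $A$ with $[A]\lesssim\delta$. By Lemma \ref{cross}(c) and \eqref{cutoff}, the second derivatives of each integral are $O(\eta^{1/2}\delta\ell^{-2}\Phi_\beta)$.
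\end{proof}

We compare two trial motions in a weaker norm. Put $\|H\|=\sup_{t,x}r^\gamma|H|$.

\begin{theorem}\label{lipschitz}
Let $\ep^{1/2}\le\delta$. Let $(W,\phi)$ and $(\tilde W,\tilde\phi)$ belong to $\W_\delta$, with the same $\Sigma$ and $h_0$. Put $H=\tilde G-G$ and $U=\tilde W-W$. Then
\[
|\tilde N-N|\lesssim\delta\big(\|H\|+\|U\|_\infty\big)\Phi_\gamma,\qquad|\tilde R-R|\lesssim\|H\|+\delta\|U\|_\infty.
\]
\end{theorem}

\begin{proof}
Integrating $H$ from infinity gives $|\tilde\phi-\phi|\lesssim\|H\|r^{1-\gamma}$. Hence $|\tilde N_4-N_4|\lesssim\delta\|H\|r^{-\gamma}$. For the other terms we estimate the derivative $\partial_\theta$ along the segment $(W+\theta U,G+\theta H)$. It is linear in $(U,H)$, so we may treat $U$ and $H$ separately and normalize each to have norm at most $1$.

First let $U=0$. By \eqref{forcing} and the stability of $\rho$, we have $|\partial_\theta z|\lesssim r^{2-\gamma}\rho/b$. Thus
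\[
\partial_\theta I=\int H(s,z)\,ds+O(\delta\mathcal E_\gamma),\qquad\int|H(s,z)|\,ds\lesssim b^{1-\gamma}.
\]
Using \eqref{Ibound} and \eqref{error}, we get
\[
\partial_\theta n=-\nabla\mu(v)\cdot\int\big(H(s,z)-H(s,z_0)\big)ds+O(\delta\mathcal E_\gamma).
\]
Lemma \ref{lens} with $\lambda=\gamma$ and $j=0$ now gives $|\partial_\theta N_1|\lesssim\delta r^{-\gamma}$. On the support of $h$, where $\rho(0)\approx1$, the derivatives of $z(0)$ and $u(0)$ are $O(r^{2-\gamma})$. Hence $|\partial_\theta N_3|\lesssim\ep r^{-\gamma}$.

Next let $H=0$. We correct $\partial_\theta$ so that it keeps the crossing of the free ray fixed. Let $Z=\partial_\theta+\bar U\partial_{v_1}$, where $\bar U$ is the average of $U$ over $[\tau_0,t]$ in Case I, and $\bar U=0$ in Case II. Then
\[
|Zz_0|=\Big|\int_s^tU-(t-s)\bar U\Big|\lesssim\rho,\qquad|Zv|+|\dv Z|\lesssim1,
\]
where the last bound uses $|\partial_v\tau_0|\lesssim T_0$ in Case I. It follows that $|Zz|\lesssim\rho$ and $|ZI|+|ZI_0|\lesssim\delta b^{-\alpha}$. So by \eqref{bint},
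\[
|\partial_\theta N_1|=\Big|\int(Z+\dv Z)n\,dv\Big|\lesssim\delta r^{-\alpha}\le\delta r^{-\gamma}.
\]
In the same way $|\partial_\theta N_3|\lesssim\ep r^{-2}$.

A point of $D$ belongs to Case II and has $r\approx1$. There the preceding bounds give $|\partial_\theta f^p|\lesssim\|H\|+\delta\|U\|_\infty$. Since $|f^p-\mu|\lesssim\delta$, this proves the estimate of $R$. It also shows that $|\partial_\theta S|\lesssim1$ at fixed $(\tau,y,w)$.

For $N_2$ we treat $U$ and $H$ together. We use $Z=\partial_\theta+\bar U\partial_{v_1}$, where now $\bar U$ is the average of $U$ over $[\tau,t]$. Since $|\partial_v\tau|\lesssim T$, we again have $|\dv Z|\lesssim1$. On $[\tau,t]$ the field $Zz$ solves \eqref{jacobi} with
\[
J_0=e_1\Big(\int_s^tU-(t-s)\bar U\Big)+\int_s^t(s'-s)H\,ds',\qquad|J_0|\lesssim\sigma+T_1\la T\ra^{2-\gamma}.
\]
Hence $|Zz|\lesssim\la T\ra^{2-\gamma}(\sigma+T_1)$. By \eqref{crossing}, $|Z(\tau,y)|\lesssim T_1\la T\ra^{2-\gamma}$ and $|Zw|\lesssim\la T\ra^{2-\gamma}$. Let $\chi$ be a smooth approximation of $1_\Sigma$. By Lemma \ref{front} and \eqref{cutoff},
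\[
\Big|\partial_\theta\int\chi S\,dv\Big|=\Big|\int(Z+\dv Z)(\chi S)\,dv\Big|\lesssim r^{2-\gamma}\ep^{1/2}\Phi_2=\ep^{1/2}\Phi_\gamma.
\]
Integrating in $\theta$ and letting $\chi\to1_\Sigma$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We first solve the two fixed point problems.

\begin{lemma}\label{fixed}
There are constants $\delta_0>0$ and $C_2\ge1$ with the following property. If $\ep$ is small and $2C_2\ep^{1/2}\le\delta\le\delta_0$, then the scheme \eqref{scheme} has exactly one fixed point in $\W_\delta$, both in the initial value problem and in the steady problem.
\end{lemma}

\begin{proof}
Choose first $\eta$, and then $\delta_0$, sufficiently small. By Theorem \ref{apriori} and Lemma \ref{conv}(b), $\phi_W$ satisfies the bounds of the class with the constant $C_2\ep^{1/2}+\delta/2\le\delta$. In the initial value problem $N=0$ for $t<0$. Hence $\phi_W=0$ for $t<0$ by Lemma \ref{kernel}. In the steady problem $N$, $R$ and $\phi_W$ are independent of $t$.

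Let $V^0$ be the solution of the differential equation in \eqref{scheme} with $R=0$. It moves monotonically from $V_0$ to $V_E$. Since $F_{00}'\ge c_E$ on $[W_-,W_+]$, we have $|V_W-V^0|\le\|R\|_\infty/c_E\lesssim\delta$. So $V_W$ satisfies \eqref{classW}. In the steady problem, $|V_W-V_E|\lesssim\delta$. Thus in both problems the scheme preserves the class.

The class is complete for the distance $\|\tilde G-G\|+\delta_0^{1/2}\|\tilde W-W\|_\infty$. By Theorems \ref{apriori} and \ref{lipschitz} and Lemma \ref{conv}(a), the images of two trial motions satisfy
\begin{align*}
\|\nabla\tilde\phi_{\tilde W}-\nabla\phi_W\|&\lesssim\delta\big(\|\tilde G-G\|+\|\tilde W-W\|_\infty\big),\\
\|\tilde V_{\tilde W}-V_W\|_\infty&\le\|\tilde R-R\|_\infty/c_E\lesssim\|\tilde G-G\|+\delta\|\tilde W-W\|_\infty.
\end{align*}
So the scheme has Lipschitz constant $O(\delta_0^{1/2})$, and it is a contraction if $\delta_0$ is small.
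\end{proof}

By Lemma \ref{conv}(a) and (c), the fixed points are exactly the solutions of the form \eqref{fdef} in the class. Taking $\delta=\delta_0$ gives the uniqueness statement of Theorem \ref{main}. From now on we take $\delta=2C_2\ep^{1/2}$, and we denote the two fixed points by $(V,\phi)$ and $(V_\infty,\phi_\infty)$. Since $f^p$ is continuous for $t\ge0$, so is $R$, and $V\in C^1([0,\infty))$. Part (i) follows from the definition of $\W_\delta$, from \eqref{Ibound}, \eqref{bint} and \eqref{N2}, and from $\alpha>a$.

To prove convergence, we introduce the bounded nonincreasing functions
\[
d(t)=\sup_{s\ge t}\sup_xr^\gamma|G(s,x)-G_\infty(x)|,\qquad e(t)=\sup_{s\ge t}|V(s)-V_\infty|.
\]
The next lemma says that the remote past has little effect near the disk.

\begin{lemma}\label{memory}
There is a constant $t_0\geq 1$ such that, for $t\ge t_0$,
\begin{align}
d(t)&\lesssim\delta\big(d(t/2)+e(t/2)+t^{-a}\big),\label{dmem}\\
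|R(t)-R_\infty|&\lesssim d(t/2)+\delta e(t/2)+\delta t^{-a}.\label{Rmem}
\end{align}
\end{lemma}

\begin{proof}
Fix $t\ge t_0$, and let $\Omega=\{(s,x):3t/4\le s\le t,\ |x|\le c_3t\}$ with $c_3$ small. We truncate the two solutions at time $t/2$. That is, we consider the trial motions
\[
\big(V(\max(s,t/2)),\ 1_{s\ge t/2}\,\phi\big),\qquad\big(V_\infty,\ 1_{s\ge t/2}\,\phi_\infty\big),
\]
both with $\Sigma=\R\times D$ and $h_0=0$. They belong to $\W_\delta$. By Theorem \ref{lipschitz}, their densities $N$ differ by $O(\delta(d+e)(t/2)\Phi_\gamma)$, and their forces $R$ differ by $O(d(t/2)+\delta e(t/2))$.

We now estimate the effect on $\Omega$ of truncating either solution. The rays are unchanged after time $t/2$. The term $N_4$ is unchanged. If $c_3$ is small and $t_0$ is large, then $h=0$ on $\Omega$, and also on $D$ after time $t/2$. Before time $t/2$, a primary ray through a point $(s_0,x)\in\Omega$ satisfies $\rho(s)\gtrsim s_0-s\ge t/4$. By \eqref{classG} and \eqref{coarse}, the parts $I''$ and $I_0''$ of $I$ and $I_0$ that come from $s<t/2$ therefore satisfy
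\[
|I''|\lesssim\delta t^{-\alpha},\qquad|I''-I_0''|\lesssim\delta^2t^{-\alpha}b^{-\alpha}.
\]
So by \eqref{ndef}, the truncation changes $n$ by $O(\delta^2t^{-\alpha}b^{-\alpha})$. By \eqref{bint}, it changes $N_1$ by $O(\delta^2t^{-\alpha}r^{-\alpha})$.

The rays that contribute to $N_2$ on $\Omega$ cross the plane at times $\tau\ge5t/8$, if $c_3$ is small. At such times the truncation changes $f^p$ on $D$, and hence $S$ and $R$, by $O(\delta t^{-\alpha})$. By \eqref{cutoff}, it changes $N_2$ by $O(\delta t^{-\alpha}\Phi_2)$. Since $\alpha>a$ and $\alpha>\gamma$, we have proved \eqref{Rmem}, as well as
\[
|N-N_\infty|\lesssim\delta\big(d(t/2)+e(t/2)+t^{-a}\big)\Phi_\gamma\quad\text{on }\Omega.
\]

Let $|x|\le c_3t/2$. In the formulas $\phi=\Gamma_V*N$ and $\phi_\infty=\Gamma_{V_\infty}*N_\infty$ at the point $(t,x)$, we split the integrals into the parts over $\Omega$ and over its complement. By Lemma \ref{conv}(a), the parts over $\Omega$ contribute to $G-G_\infty$ at most
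\[
C\delta\big(d(t/2)+e(t/2)+t^{-a}\big)r^{-\gamma}.
\]
This includes the change of kernel, which involves $V$ only on $[3t/4,t]$. On the complement we have $|\zeta|\gtrsim t$ and $|N|+|N_\infty|\lesssim\delta\Phi_\beta$. By the same lemma these parts contribute $O(\delta t^{-1-\beta})$, which is $O(\delta t^{-a}r^{-\gamma})$ because $a+\gamma=1+\alpha$.

If instead $|x|\ge c_3t/2$, then \eqref{classG} gives directly $r^\gamma|G-G_\infty|\lesssim\delta r^{-a}\lesssim\delta t^{-a}$. Taking the supremum over $x$ and over later times proves \eqref{dmem}.
\end{proof}

Since $E=F_{00}(V_\infty)+R_\infty$, the velocity satisfies
\begin{equation}\label{ode}
\frac d{dt}(V-V_\infty)=-\big(F_{00}(V)-F_{00}(V_\infty)\big)-(R-R_\infty).
\end{equation}
We integrate from $t/2$ to $t$, using $F_{00}'\ge c_E$ and \eqref{Rmem}. For $t\ge2t_0$ this gives
\[
e(t)\lesssim t^{-a}+d(t/4)+\delta e(t/4).
\]
Inserting \eqref{dmem}, we obtain for $t\ge4t_0$
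\[
(d+e)(t)\le C\delta\,(d+e)(t/8)+Ct^{-a}.
\]
Choose $\ep_0$ so small that $8^aC\delta\le1/2$. Since $d+e$ is bounded, iteration yields $(d+e)(t)\lesssim(1+t)^{-a}$. Returning to \eqref{dmem} and then to \eqref{Rmem}, and using $d+|R|+|R_\infty|\lesssim\delta$ for $t\le 2t_0$, we find
\[
d(t)+|R(t)-R_\infty|\lesssim\delta(1+t)^{-a}.
\]
This proves \eqref{Gdecay}. Integrating \eqref{ode} from $0$ to $t$ gives
\[
|V(t)-V_\infty|\le|V_0-V_\infty|e^{-c_Et}+C\delta\int_0^te^{-c_E(t-s)}(1+s)^{-a}ds,
\]
which implies \eqref{Vdecay}.

Finally, the translates $V(t+\cdot)$ and $G(t+\cdot,\cdot)$ converge locally uniformly to $V_\infty$ and $G_\infty$. Hence the rays and their crossing data converge. So does $I$, since its tail is uniformly small by \eqref{classG}. The function $h$ eventually vanishes on every compact set, and the steady rays through the rim of $D$ form a null set. Therefore \eqref{fdef} converges to $f_\infty$ almost everywhere and boundedly, hence in $L^1_{loc}$. \qed

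\end{document}
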